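\documentclass[aps,onecolumn]{revtex4}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Prob}{\mathbb{P}}
\newenvironment{proof}{\par\noindent\emph{Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}
\title{Exact Rate of Divergence of the Pressure Series\\
at First Order Phase Transition Points, for Arbitrary Competing Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider lattice models ($d\geq2$) with bounded finite range interactions
depending analytically on a parameter, at a first order transition. We assume a
Peierls estimate for the phase from which the transition is approached, and
nothing about the other phases. We prove that the pressure has no analytic
continuation, and we determine the exact rate of divergence of its Taylor
series: $\limsup_k\,(|p^{(k)}|/k!^{\frac{d}{d-1}})^{1/k}
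=(\frac{d-1}{d}\kappa)^{-\frac{d}{d-1}}$, where $\kappa$ is the surface order
rate at which large droplets become improbable. This is the value predicted by
the droplet model. The result applies at low temperature to all Pirogov-Sinai
models, with any finite number of ground states, along any analytic path and at
multiple points as well. It also applies to the condensation of lattice fluids
with arbitrary internal degrees of freedom, for which no expansion of the dense
phase is available.
\end{abstract}
\maketitle

\section{Introduction}
In the theory of van der Waals, a gas gives no sign that it is about to condense.
Its isotherm is part of an analytic curve, which goes on beyond the transition
point and is read there as a metastable state. The same is true of lattice
models in the limit of infinitely long and weak interactions \cite{LebPen}.

For short range forces, Andreev \cite{Andreev}, Fisher \cite{Fisher} and Langer
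\cite{Langer} predicted the opposite. At the transition point, a droplet of the
new phase carrying an excess $Q$ of the order parameter appears with probability
of order $\exp(-\kappa|Q|^{\alpha})$, where
\begin{equation}
\alpha=\frac{d-1}{d}\,.
\end{equation}
If droplets are treated as an ideal gas, the $k$-th derivative of the pressure is
the $k$-th moment of $Q$. Up to subexponential factors, this gives
\begin{equation}\label{Edrop}
|p^{(k)}|\approx k!^{1/\alpha}\,(\alpha\kappa)^{-k/\alpha}\,,
\end{equation}
and the Taylor series diverges. A mechanism of this kind was established for
percolation by Kunz and Souillard \cite{KunzSou}.

The droplet picture thus makes two claims. The first is that the singularity does
not depend on what the droplets are filled with: there may be one competing
phase or many, and they may be as complicated as one likes. The second is that
the interaction between droplets does not change the constant in \eqref{Edrop}.
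We prove both claims, the second as an upper limit in $k$, when the phase that
surrounds the droplets is a small perturbation of a fixed configuration.

\section{Rigorous Results}
Isakov \cite{Isakov1} proved that the field derivatives of the low temperature
Ising pressure grow like $k!^{1/\alpha}$, up to exponential factors. He later
treated two phase lattice gases under additional hypotheses \cite{Isakov2}. The
most general published theorem known to us is the following
\cite{FP1,FP2}; see \cite{Pfister} for a review.

\medskip
\noindent{\bf Friedli and Pfister (2004):}\emph{
Let $\mathcal H_0$ be a periodic finite range hamiltonian on a finite spin space,
with two periodic ground states satisfying the Peierls condition, and let
$\lambda V$ be a perturbation that lifts their degeneracy. At low temperature,
the pressure of $\mathcal H_0+\lambda V$ cannot be continued analytically in
$\lambda$ through the transition point, from either side.}
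\medskip

Their proof gives a lower bound $C^kk!^{1/\alpha}$ along a sequence of orders,
without identifying the optimal $C$. It relies on the phase diagram for complex
$\lambda$, and therefore on convergent expansions for both phases. The same
authors treated Kac potentials \cite{FP3}. They also announced in \cite{FP2} an
extension to the Potts model with many states and to more than two ground states,
for instance along two lines through the triple point of the Blume-Capel model.
The case of several phases was deferred to a separate paper, which we have not
found. Droplets have recently been used to prove a different property of the Ising
pressure, its differential transcendence in the temperature \cite{LuoTian}.

\paragraph{Models with a Stable Vacuum.}
Let $d\geq2$. The spins take values in a finite measure space $(S,\nu)$ with a
distinguished atom $o$ of mass one, called the \emph{vacuum}. The hamiltonian,
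which includes the inverse temperature, is
\begin{equation}\label{EH}
H_\lambda(\sigma)=\sum_{x\in\Z^d}U_\lambda\big(\sigma_{x+\{0,1\}^d}\big)\,.
\end{equation}
The measurable function $U_\lambda$ is analytic and uniformly bounded for
$\lambda$ in a complex neighbourhood of $0$, and real for real $\lambda$. Any
bounded periodic finite range interaction takes this form once the sites are
grouped into blocks. Subtracting an analytic function of $\lambda$, we assume
$U_\lambda(o,\dots,o)=0$. The pressure is denoted by $p(\lambda)$.

Distances and connectedness in $\Z^d$ refer to the maximum norm. We write $\bar A$
for the set of sites at distance at most $1$ from $A$, $\partial A$ for the set
of sites of $A$ adjacent to $A^c$, and $A^\circ=A\setminus\overline{\partial A}$.
A \emph{shape} is a non-empty finite connected set with connected complement. A
\emph{droplet} $\omega$ is a shape $D$ together with spins $\sigma_D$ such that
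$\sigma_x\neq o$ for all $x\in\partial D$. The other spins of $D$ are arbitrary.
The droplets of a configuration with finitely many spins different from $o$ are
the components of the complement of the infinite cluster of $o$'s.

Let $H_\lambda(\omega)$ be the energy of $\omega$ in the vacuum, and let
$\int_D\dd\omega$ denote the integral, for the product measure, over the droplets
of shape $D$. Set
\begin{equation}\label{EZ}
W_\lambda(D)=\int_De^{-H_\lambda(\omega)}\dd\omega\,,\qquad
Z_\lambda(\Lambda)=\sum_{\{D_i\}}\prod_iW_\lambda(D_i)\,,
\end{equation}
where the sum is over the families of shapes in $\Lambda$ at mutual distance at
least $2$. When $\Lambda^c$ is connected, $Z_\lambda(\Lambda)$ is the usual
partition function with boundary condition $o$. We say that the vacuum is
\emph{stable} at a real $\lambda$ if
\begin{equation}\label{Estable}
w_\lambda(D):=\frac{W_\lambda(D)}{Z_\lambda(D^\circ)}\leq e^{-\tau|\partial D|}
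\qquad\text{for all shapes }D\,.
\end{equation}
The constant $\tau$ depends only on $d$, and is fixed in \eqref{Etau}. The
\emph{charge} of a droplet is its excess of the observable conjugate to $\lambda$:
\begin{equation}
Q(\omega)=-\frac{\dd}{\dd\lambda}
\Big(H_\lambda(\omega)+\log Z_\lambda(D^\circ)\Big)\Big|_{\lambda=0}\,.
\end{equation}
Let $P(q)$ be the probability that the origin belongs to a droplet with
$|Q|\geq q$, at $\lambda=0$, in the thermodynamic limit with boundary condition
$o$. This limit exists when the vacuum is stable at $0$. Define
\begin{equation}\label{Ekappa}
\kappa=\liminf_{q\to\infty}\,-q^{-\alpha}\log P(q)\,.
\end{equation}

\begin{theorem}\label{T1}
Assume that $p$ is not differentiable at $0$, and that the vacuum is stable on a
set $\mathcal S$ of positive values of $\lambda$ accumulating at $0$. Then
$0<\kappa<\infty$, and there are real numbers $a_k$ such that, for every $n$,
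\begin{equation}\label{Eexp}
p(\lambda)=\sum_{k\leq n}\frac{a_k}{k!}\lambda^k+O(\lambda^{n+1})
\qquad\text{as }\lambda\searrow0\text{ in }\mathcal S\,.
\end{equation}
They satisfy
\begin{equation}\label{Emain}
\limsup_{k\to\infty}\Big(\frac{|a_k|}{k!^{1/\alpha}}\Big)^{1/k}
=(\alpha\kappa)^{-1/\alpha}\,.
\end{equation}
This value is attained along a sequence of even $k$ with $a_k>0$, and along all
even $k$ if \eqref{Ekappa} is a limit. In particular, no function analytic at $0$
agrees with $p$ on an interval $(0,\delta)$. If $\mathcal S$ contains such an
interval, then $p$ is $C^\infty$ on $[0,\delta)$ for small $\delta$, and
$a_k=p^{(k)}(0^+)$.
\end{theorem}
Nothing is assumed about the phases present at $\lambda<0$, or about those that
coexist with the vacuum at $\lambda=0$. We now give two classes of models to which
the theorem applies.

\paragraph{Multiphase Models.}
Let the spin space be finite. Let $\mathcal H_0$ be a periodic finite range
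hamiltonian with finitely many periodic ground states $\psi_1,\dots,\psi_r$,
satisfying the Peierls condition \cite{PS}; this condition is recalled in the
proof. Consider
\begin{equation}
H_\lambda=\beta(\lambda)\big(\mathcal H_0+V_\lambda\big)\,,
\end{equation}
where $\beta$ and the interaction $V_\lambda$, of fixed period and range, are
real analytic in $\lambda$. Let $\|V_\lambda\|$ be the supremum of the energy of
$V_\lambda$ per site.

\begin{theorem}\label{T2}
There exist $\beta_0<\infty$ and $\epsilon_0>0$, depending only on
$\mathcal H_0$ and on the period and range of $V$, with the following property.
Suppose that $p$ is not differentiable at $\lambda^*$, and that
$\beta(\lambda^*)>\beta_0$ and $\|V_{\lambda^*}\|<\epsilon_0$. Then Theorem
\ref{T1} applies on each side of $\lambda^*$, with a suitable ground state as the
vacuum. In particular, $p$ has no analytic continuation through $\lambda^*$ from
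either side.
\end{theorem}
For $r=2$ and $V_\lambda=\lambda V$, this gives the result of \cite{FP1,FP2},
together with the exact rate \eqref{Emain}. In general the parameter can be a
field, the temperature, or any combination of couplings, and no assumption is
made on the form of the phase diagram. In the Blume-Capel model, for example, the
theorem applies to every line through the triple point in the plane of the two
fields.

\paragraph{Fluids with Internal Degrees of Freedom.}
Let each site be either empty ($\sigma_x=o$, $n_x=0$) or occupied ($n_x=1$) by a
particle whose internal state $\sigma_x$ lies in an arbitrary probability space.
Let $\Phi$ be any bounded symmetric measurable function of two internal states,
and
\begin{equation}\label{Efluid}
H=\sum_{\langle xy\rangle}\Big(J|n_x-n_y|+n_xn_y\Phi(\sigma_x,\sigma_y)\Big)
-\mu\sum_xn_x\,,
\end{equation}
where $\langle xy\rangle$ runs over the nearest neighbour bonds.

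\begin{theorem}\label{T3}
There exists $J_0=J_0(d,\|\Phi\|_\infty)$ such that for $J\geq J_0$ the density
jumps at some $\mu_c$, and Theorem \ref{T1} applies with $\lambda=\mu_c-\mu$ and
$\mathcal S=(0,\infty)$. In particular, the pressure of the gas is $C^\infty$ up
to $\mu_c$, and has no analytic continuation through $\mu_c$.
\end{theorem}
This class contains the annealed diluted $O(n)$ models \cite{CKS,CSZ} with strong
attraction. The coupling $\Phi$ can be chosen so that the undiluted model breaks a
continuous symmetry, or is critical. The dense phase is then outside the scope of
the contour expansions used in \cite{Isakov1,Isakov2,FP2}.

\section{Method}
From Isakov \cite{Isakov1} we take the idea of admitting droplets in order of
increasing size, and of estimating the contribution of each size by a saddle
point method. The radius of analyticity must then be nearly optimal, a point
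stressed in \cite{FP1,FP2}, where it is obtained from isoperimetric constants.

Our argument differs in three ways. The interior of a droplet is never expanded:
it is a positive measure, and complex $\lambda$ only tilts it. Droplets are
ordered by charge rather than by volume, and the radius of analyticity comes from
the definition of $\kappa$ and H\"older's inequality. Finally, droplets are
switched on continuously, so that each increment of the pressure is an exact
integral of droplet densities.

Until the proof of Theorem \ref{T1} is complete, we work under its hypotheses. By
continuity, \eqref{Estable} holds at $\lambda=0$. We fix $K\geq1$ such that
$|\partial_\lambda^jH_\lambda(\omega)|\leq K^j|D|$ for $j=1,2$ and $\lambda$ near
$0$. Then
\begin{equation}\label{EQ}
|Q(\omega)|\leq2K|D|\,.
\end{equation}
The letters $c,C$ denote positive constants whose values may change.

\paragraph{Cluster Expansion.}
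For a shape $D$, the sets $\partial D$ and $\bar D\setminus D$ are connected
\cite{Timar,FV}. Hence there are at most $C^n$ shapes containing the origin with
$|\partial D|=n$, where $C=C(d)$. The Loomis-Whitney inequality gives
$|D|^\alpha\leq|\partial D|$.

Call two shapes compatible if their boundaries are at distance at least $2$. Since
boundaries are connected, this means that the shapes are at distance at least $2$,
or that they are nested, as in $D'\subset D^\circ$. Let $\Xi_\Lambda(w)$ be the sum
of $\prod_iw(D_i)$ over the compatible families in $\Lambda$. Iterating the
identity $W(D)=w(D)Z(D^\circ)$, as Minlos and Sinai did \cite{MS}, we get
$Z(\Lambda)=\Xi_\Lambda(w)$. This holds for any complex weights $W$ in
\eqref{EZ}, provided that the $Z(D^\circ)$ do not vanish.

We use the convergence theorem for polymer models \cite{KP,FV} in the following
form. There is $\tau_1=\tau_1(d)$ such that, if
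\begin{equation}
\|w\|:=\sup_D|w(D)|e^{\tau_1|\partial D|}\leq1\,,
\end{equation}
then $F_\Lambda(w)=\log\Xi_\Lambda(w)$ is an absolutely convergent sum over
clusters of shapes in $\Lambda$. Moreover, the moduli of the terms of all clusters
covering a given site add up to at most $3^{-d}$. In particular
$\sum_{D\ni0}e^{-\tau_1|\partial D|}\leq1$. We set
\begin{equation}\label{Etau}
\tau=4d(\tau_1+10)\,.
\end{equation}

It follows that $|F_\Lambda|\leq|\Lambda|$. For translation invariant $w$, the limit
$f(w)=\lim F_\Lambda(w)/|\Lambda|$ along cubes exists, and $|f|\leq1$. For
$D\subset\Lambda$, put
$T_{\Lambda,D}=F_\Lambda-F_{\Lambda\setminus\bar D}-F_{D^\circ}$. Every cluster
contributing to $T_{\Lambda,D}$ meets
$\bar D\setminus D^\circ=\overline{\partial D}$. Therefore
$|T_{\Lambda,D}|\leq|\partial D|$, and $T_{\Lambda,D}$ has a limit $T_D$ as
$\Lambda\nearrow\Z^d$.

The functions $F_\Lambda$, $f$ and $T_D$ are analytic on the unit ball, and real
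for real $w$. We shall use Cauchy's estimate: if such a function is bounded by
$M$, then for $\|w\|\leq\frac12$ its first and second derivatives in a direction
of norm one are bounded by $2M$ and $8M$.

Let $v(\omega)=e^{-H_0(\omega)}/Z_0(D^\circ)$. At $\lambda=0$, the probability
density of the droplet $\omega$ in a volume $\Lambda$ is
$v(\omega)e^{-T_{\Lambda,D}(w_0)}$. It is at most $v(\omega)$, because
$Z_0(\Lambda)\geq Z_0(\Lambda\setminus\bar D)Z_0(D^\circ)$. Its limit
$\rho(\omega)=v(\omega)e^{-T_D(w_0)}$ thus satisfies
\begin{equation}\label{Erho}
e^{-|\partial D|}v\leq\rho\leq v\,,\qquad
\int_Dv\,\dd\omega\leq e^{-\tau|\partial D|}\,.
\end{equation}
We write $\int\dd\omega=\sum_{D\ni0}\int_D\dd\omega$. By dominated convergence,
$P(q)=\int_{|Q|\geq q}\rho\,\dd\omega$.

\paragraph{Large Droplets.}
The phase transition is used only in the next lemma.

\begin{lemma}\label{L1}
$0<\kappa<\infty$.
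\end{lemma}
\begin{proof}
If $|Q|\geq q$, then $|\partial D|\geq(q/2K)^\alpha$ by \eqref{EQ}. Hence
$P(q)\leq e^{-(q/2K)^\alpha}$, and $\kappa>0$.

Since $\log Z_\lambda(\Lambda)+K^2|\Lambda|\lambda^2/2$ is convex, so is
$p(\lambda)+K^2\lambda^2/2$. Thus $p'(0^+)-p'(0^-)=2\Delta$ with $\Delta>0$. Let
$\Lambda$ be a cube of side $L$ containing the origin. The interaction is bounded
and of finite range, and $\nu(S\setminus\{o\})>0$. So $\log W_\lambda(\Lambda)$ and
$\log Z_\lambda(\Lambda^\circ)$ both equal $p(\lambda)L^d+O(L^{d-1})$, uniformly for
small real $\lambda$.

Let $m=L^{-d}\partial_\lambda\log Z_\lambda(\Lambda^\circ)|_{\lambda=0}$. Either
$m\leq p'(0^+)-\Delta$ or $m\geq p'(0^-)+\Delta$. Take $\lambda=M/L$ in the first
case and $\lambda=-M/L$ in the second. Then
$p(\lambda)-p(0)-\lambda m\geq\Delta|\lambda|-K^2\lambda^2/2$, so that
\begin{equation}
\int_\Lambda v\,e^{\lambda Q}\dd\omega
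\geq e^{-(\lambda m+K^2\lambda^2/2)L^d}\,\frac{W_\lambda(\Lambda)}{Z_0(\Lambda^\circ)}
\geq\exp\Big((\Delta M-C)L^{d-1}-K^2M^2L^{d-2}\Big)\,,
\end{equation}
with $C$ independent of $M$. Fix $M$ such that $\Delta M/2>C+1$. The droplets with
$|Q|<\Delta L^d/2$ contribute at most $e^{\Delta ML^{d-1}/2}$ to the integral. For
large $L$, the others therefore contribute at least $1$. Since
$\lambda Q\leq2KML^{d-1}$, their $v$-measure is at least $e^{-2KML^{d-1}}$. By
\eqref{Erho}, $P(\Delta L^d/2)\geq e^{-C'L^{d-1}}$, and $\kappa<\infty$.
\end{proof}

We now fix the radius of analyticity:
\begin{equation}
r_q=\theta\kappa\,q^{-1/d}\,,\qquad\theta=1-\frac1{2d}\,.
\end{equation}
What matters is that $\alpha<\theta<1$. The inequality $\theta<1$ gives the next
lemma, and $\theta>\alpha$ will place the saddle point inside the disc.

\begin{lemma}\label{L2}
For $q$ large enough and all shapes $D$,
\begin{equation}
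\int_D1_{\{|Q|\leq q\}}\,v\,e^{r_q|Q|}\dd\omega\leq e^{-(\tau_1+8)|\partial D|}\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\theta'=1-\frac1{4d}$. Since $\theta/\theta'<1$, the definition of $\kappa$
shows that $A_0=1+\int\rho\,e^{(\theta/\theta')\kappa|Q|^\alpha}\dd\omega$ is
finite. If $|Q|\leq q$, then $r_q|Q|\leq\theta\kappa|Q|^\alpha$. H\"older's
inequality and \eqref{Erho} bound the integral by
\begin{equation}
e^{|\partial D|}A_0^{\theta'}\Big(\int_D\rho\,\dd\omega\Big)^{1-\theta'}
\leq A_0\,e^{-(\tau_1+9)|\partial D|}\,.
\end{equation}
This proves the claim when $|\partial D|\geq\log A_0$. Up to translation, only
finitely many shapes remain. For these, $r_q|Q|\leq1$ when $q$ is large, and the
claim follows from \eqref{Erho}.
\end{proof}

\paragraph{Restricted Pressures.}
Define the size of a droplet and, for real $q$, a cutoff:
\begin{equation}
s(\omega)=\big\lceil\max\{|Q|,|D|^{2/3}\}\big\rceil\,,\qquad
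\chi_q(\omega)=\min\{1,(q-s(\omega))_+\}\,.
\end{equation}
Let $W_{q,\lambda}(D)=\int_D\chi_qe^{-H_\lambda}\dd\omega$. Define $Z_{q,\lambda}$
and $w_{q,\lambda}$ from these weights as in \eqref{EZ} and \eqref{Estable}. For
$q\geq4$, \eqref{EQ} shows that $\chi_q=1$ when $|D|\leq q/4K$. Consequently
\begin{equation}\label{Esame}
w_{q,\lambda}(D)=w_\lambda(D)\quad\text{unless}\quad
|\partial D|\geq\ell_q:=(q/4K)^\alpha\,.
\end{equation}

\begin{lemma}\label{L3}
There is $q_0$ such that the following holds for $q\geq q_0$, on the disc
$|\lambda|\leq r_q$. The weights $w_{q,\lambda}(D)$ are analytic, and
\begin{equation}\label{Eind}
|\partial_\lambda^jw_{q,\lambda}(D)|\leq K^je^{-(\tau_1+1)|\partial D|}\,,
\qquad j=0,1,2\,.
\end{equation}
For every droplet with $s(\omega)\leq q$,
\begin{equation}\label{Etilt}
\rho_{q,\lambda}(\omega):=
\frac{e^{-H_\lambda(\omega)}}{Z_{q,\lambda}(D^\circ)}\,e^{-T_D(w_{q,\lambda})}
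=\rho(\omega)\,e^{\lambda Q+g(\lambda)}\,,
\end{equation}
where $g=g_{q,\omega}$ is analytic, real for real $\lambda$, and
$|g|\leq Cq^{-\frac1{2d}}|\partial D|$.
\end{lemma}
\begin{proof}
First take $\lambda=0$ and $|D|\leq q^{3/2}$. The ratio
$Z_{q,0}(D^\circ)/Z_0(D^\circ)$ is the Gibbs expectation of the product of the
$\chi_q$ over all droplets. This product differs from $1$ with probability at most
\begin{equation}
|D|\sum_{D'\ni0:\,|\partial D'|\geq\ell_q}e^{-\tau|\partial D'|}
\leq q^{3/2}e^{-\ell_q}\,.
\end{equation}
The $\lambda$-derivative of the energy in $D^\circ$ is at most $Kq^{3/2}$ in
modulus. Hence the values at $0$ of $\log Z_{q,\lambda}(D^\circ)$ and
$\log Z_\lambda(D^\circ)$ differ by $O(q^3e^{-\ell_q})$, and so do their first
derivatives.

We prove \eqref{Eind} by induction on $|D|$. It holds for the shapes contained in
$D^\circ$, so $Z_{q,\lambda}(D^\circ)=\exp F_{D^\circ}(w_{q,\lambda})\neq0$. If
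$|D|>q^{3/2}$, then $w_{q,\lambda}(D)=0$. Assume therefore $|D|\leq q^{3/2}$. On the
shapes in $D^\circ$ we have $\|\partial_\lambda^jw_{q,\lambda}\|\leq K^j/2$. By
Cauchy's estimate and the chain rule, the first two $\lambda$-derivatives of
$F_{D^\circ}(w_{q,\lambda})$ are bounded by $K|D|$ and $3K^2|D|$. Thus
$h(\lambda)=-H_\lambda(\omega)-F_{D^\circ}(w_{q,\lambda})$ satisfies
\begin{equation}
|h'|\leq2K|D|\,,\qquad|h''|\leq4K^2|D|\,.
\end{equation}
Now $r_q^2|D|\leq r_q^2|D|^{1/d}|\partial D|
\leq\kappa^2q^{-\frac1{2d}}|\partial D|$. Taylor's formula and the first step give
\begin{equation}\label{Eh}
|h(\lambda)-\log v(\omega)-\lambda Q|\leq Cq^{-\frac1{2d}}|\partial D|\,,
\end{equation}
where $C$ depends only on $K$, $\kappa$ and $d$. For large $q$ the right side is at
most $|\partial D|$. Since $w_{q,\lambda}(D)=\int_D\chi_qe^{h}\dd\omega$ and
$|D|\leq|\partial D|^2$, Lemma \ref{L2} yields
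\begin{equation}
|\partial_\lambda^jw_{q,\lambda}(D)|
\leq8K^j|\partial D|^4e^{-(\tau_1+7)|\partial D|}\,.
\end{equation}
As $8n^4e^{-6n}\leq1$ for $n\geq1$, the induction is complete.

By \eqref{Esame} and \eqref{Eind}, at every real $\lambda$ in the disc where the
vacuum is stable,
\begin{equation}\label{Eclose}
\|w_{q,\lambda}-w_\lambda\|\leq2e^{-\ell_q}\,.
\end{equation}
Using this at $0$, we get $\|w_{q,\lambda}-w_0\|\leq Kr_q+2e^{-\ell_q}$ on the whole
disc. By Cauchy's estimate,
$|T_D(w_{q,\lambda})-T_D(w_0)|\leq Cq^{-1/d}|\partial D|$. Together with
\eqref{Eh}, this proves \eqref{Etilt}.
\end{proof}

The restricted pressure $p_q(\lambda)=f(w_{q,\lambda})$ is therefore analytic for
$|\lambda|\leq r_q$. For non-integer $q$ we have
$\partial_q\chi_q=1_{\{s=\lfloor q\rfloor\}}$, and
\begin{equation}
\partial_q\log Z_{q,\lambda}(\Lambda)=\sum_{D\subset\Lambda}
\partial_qW_{q,\lambda}(D)\,
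\frac{Z_{q,\lambda}(\Lambda\setminus\bar D)}{Z_{q,\lambda}(\Lambda)}\,.
\end{equation}
Only finitely many shapes contribute, up to translation. We integrate in $q$,
divide by $|\Lambda|$ and use bounded convergence. For $|\lambda|\leq r_q$, the
result is
\begin{equation}\label{Ephi}
p_q(\lambda)=p_{q_0}(\lambda)+\int_{q_0}^q\phi_t(\lambda)\,\dd t\,,\qquad
\phi_q(\lambda)=\int_{s=\lfloor q\rfloor}\rho_{q,\lambda}(\omega)\,
\frac{\dd\omega}{|D|}\,.
\end{equation}

Call a droplet \emph{regular} if $|\partial D|\leq s^\alpha\log s$, and split
$\phi_q=\phi_q^{\rm reg}+\phi_q^{\rm irr}$ accordingly. We increase $q_0$ if
necessary. By \eqref{Erho} and \eqref{Etilt}, with $s=\lfloor q\rfloor$,
\begin{equation}\label{Eirr}
|\phi_q^{\rm irr}(\lambda)|\leq e^{r_qq}
\sum_{D\ni0:\,|\partial D|>s^\alpha\log s}e^{-(\tau-1)|\partial D|}
\leq e^{-2\kappa q^\alpha}\,.
\end{equation}
A regular droplet of size $s=\lfloor q\rfloor$ has
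$|D|\leq s(\log s)^{1/\alpha}$, so its size is determined by its charge, and
$q-2<|Q|\leq q$. It also has $|g|=o(q^\alpha)$, uniformly in $\omega$ and $\lambda$.
Thus $|\phi_q^{\rm reg}(\lambda)|\leq P(q-2)e^{|\lambda|q+o(q^\alpha)}$, and
\begin{equation}\label{Ebound}
|\phi_q(\lambda)|\leq\exp\big(-\kappa q^\alpha+|\lambda|q+o(q^\alpha)\big)\,,
\qquad|\lambda|\leq r_q\,.
\end{equation}

\paragraph{The Asymptotic Expansion.}
Since $\theta<1$, \eqref{Ebound} gives
$|\phi_q^{(k)}|\leq Ck!(2/r_q)^ke^{-cq^\alpha}$ for $|\lambda|\leq r_q/2$. We can
therefore define
\begin{equation}\label{Eak}
a_k=p_{q_0}^{(k)}(0)+\int_{q_0}^\infty\phi_q^{(k)}(0)\,\dd q\,.
\end{equation}
For each $k$, the supremum of $|p_q^{(k)}|$ on $|\lambda|\leq r_q/2$ is bounded in
$q$, and $p_q^{(k)}(0)-a_k$ decays faster than any power of $q$. Given a small
$\lambda\in\mathcal S$, choose $q$ with $r_q=2\lambda$. Then
$p(\lambda)=f(w_\lambda)$, so $|p(\lambda)-p_q(\lambda)|\leq4e^{-\ell_q}$ by
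\eqref{Eclose}. Taylor's formula for $p_q$ now gives \eqref{Eexp}.

For small real $\lambda$, direct differentiation gives
$|\partial_\lambda^jw_\lambda(D)|\leq C_j|D|^jw_\lambda(D)$ for all $j$. If the vacuum
is stable on $[0,\delta)$, then $\lambda\mapsto w_\lambda$ is $C^\infty$ there in the
norm $\|\cdot\|$. Hence $p=f(w_\lambda)$ is $C^\infty$, and $a_k=p^{(k)}(0^+)$.

\paragraph{Large Orders: Upper Bound.}
Let $[\lambda^k]$ denote the $k$-th Taylor coefficient at $0$. Put
\begin{equation}
u=\frac{\kappa q^\alpha}{k}\,,\qquad y=\min\{1,\theta u\}\,,\qquad
N_k=\big(k^{\frac1{d-1}}\kappa^{-1/\alpha}\big)^k\,,
\end{equation}
so that $(q/k)^k=N_ku^{k/\alpha}$. We apply Cauchy's inequality to \eqref{Ebound}
on the circle $|\lambda|=yk/q$, which lies in the disc of radius $r_q$. For every
$\eta>0$, we obtain
\begin{equation}\label{EG}
\big|[\lambda^k]\phi_q\big|\leq C_\eta N_k\,e^{k(G(u)+\eta u)}\,,\qquad
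G(u)=\frac1\alpha\log u-u+y-\log y\,.
\end{equation}
For $u<1/\theta$, $G'(u)=\frac1{(d-1)u}-\frac1{2d}>0$. For $u>1/\theta$,
$G'(u)=\frac1{\alpha u}-1$. Since $1/\theta<1/\alpha$, the function $G$ increases
strictly up to $u=1/\alpha$ and then decreases strictly, with $G(u)/u\to-1$. Let
$M_k=N_ke^{kG(1/\alpha)}$. By Stirling's formula,
\begin{equation}\label{EM}
k!\,M_k=k!^{1/\alpha}(\alpha\kappa)^{-k/\alpha}e^{o(k)}\,.
\end{equation}

We integrate \eqref{EG}, using
$\dd q=\alpha^{-1}(k/\kappa)^{1/\alpha}u^{\frac1{d-1}}\dd u$, and take $\eta$
arbitrarily small. Also $|[\lambda^k]p_{q_0}|\leq r_{q_0}^{-k}$. Therefore
$|a_k|\leq k!\,M_ke^{o(k)}$, which is the upper bound in \eqref{Emain}.

Now fix $u_\pm$ with $1/\theta<u_-<1/\alpha<u_+$, and let $\mathcal I_k$ be the
interval of the $q$ for which $u_-\leq u\leq u_+$. The same integration shows that
the $q\notin\mathcal I_k$ contribute $O(M_ke^{-ck})$ to $a_k/k!$. For
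$q\in\mathcal I_k$, \eqref{Eirr} on the circle $|\lambda|=k/q$ gives
$|[\lambda^k]\phi_q^{\rm irr}|\leq N_ke^{k(G(u)-u-1)}\leq M_ke^{-k}$. The length of
$\mathcal I_k$ is polynomial in $k$, so
\begin{equation}\label{Ewindow}
\frac{a_k}{k!}=\int_{\mathcal I_k}[\lambda^k]\phi_q^{\rm reg}\,\dd q
+O(M_ke^{-ck})\,.
\end{equation}

\paragraph{Large Orders: Lower Bound.}
For even $k$ there is no cancellation in the integral \eqref{Ewindow}. This is a
consequence of the following saddle point estimate.

\begin{lemma}\label{L4}
Let $b>1$. There are $\varepsilon_1>0$ and $k_1$ with the following property. If
$h$ is analytic for $|z|<b$, real on the real axis, and
$|h|\leq\varepsilon\leq\varepsilon_1$, then for $k\geq k_1$
\begin{equation}
[z^k]\,e^{k(z+h(z))}\geq\frac{e^{k(1-\varepsilon)}}{3\sqrt k}\,.
\end{equation}
\end{lemma}
\begin{proof}
The first three derivatives of $h$ are $O(\varepsilon)$ for $|z|\leq(1+b)/2$. So
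there is a real $x=1+O(\varepsilon)$ with $x(1+h'(x))=1$. Cauchy's formula on the
circle $|z|=x$ gives
\begin{equation}
[z^k]\,e^{k(z+h(z))}=e^{k(x-\log x+h(x))}
\int_{-\pi}^\pi e^{k\psi(t)}\frac{\dd t}{2\pi}\,,
\end{equation}
where
\begin{equation}
\psi(t)=x(e^{it}-1-it)+\big(h(xe^{it})-h(x)-ixh'(x)t\big)\,.
\end{equation}
The second bracket is $O(\varepsilon t^2)$. For small $\varepsilon_1$ we thus have
${\rm Re}\,\psi(t)\leq-t^2/10$ on $[-\pi,\pi]$. Moreover
$\psi(t)=-\zeta t^2/2+O(|t|^3)$, with $\zeta=1+O(\varepsilon)$ real. By Laplace's
method the integral, which is real, equals $(2\pi k\zeta)^{-1/2}(1+o(1))$, uniformly
in $h$. Finally $x-\log x+h(x)\geq1-\varepsilon$.
\end{proof}

Fix $1<b<\theta u_-$. Let $q\in\mathcal I_k$, and let $\omega$ be a regular droplet of
size $\lfloor q\rfloor$. For large $k$ we have $bk/|Q|\leq r_q$, and $|g|=o(k)$
uniformly. We apply Lemma \ref{L4} with $\lambda=kz/Q$ and $h(z)=g(kz/Q)/k$. For even
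$k$, \eqref{Etilt} gives
\begin{equation}\label{Epos}
[\lambda^k]\rho_{q,\lambda}(\omega)\geq
\rho(\omega)\Big(\frac{e|Q|}{k}\Big)^ke^{-o(k)}>0\,.
\end{equation}

Choose $q_n\to\infty$ such that $P(q_n)=e^{-(\kappa+o(1))q_n^\alpha}$, and even integers
$k=k_n=\alpha\kappa q_n^\alpha+O(1)$. Fix $\eta>0$ with
$(1+\eta)^\alpha<\alpha u_+$. The regular droplets with $q_n\leq|Q|<(1+\eta)q_n$ have
$\rho$-measure at least
\begin{equation}
P(q_n)-P\big((1+\eta)q_n\big)-e^{-q_n^\alpha\log q_n}
=e^{-(\kappa+o(1))q_n^\alpha}\,.
\end{equation}
Each of them contributes to $\phi_q^{\rm reg}$ for $s<q<s+1$, and this unit interval
lies in $\mathcal I_k$ for large $n$. Their volumes are polynomial in $k$. By
\eqref{Epos}, all other regular droplets can be discarded, and
\begin{equation}
\int_{\mathcal I_k}[\lambda^k]\phi_q^{\rm reg}\,\dd q
\geq\Big(\frac{eq_n}{k}\Big)^ke^{-\kappa q_n^\alpha-o(k)}=M_ke^{-o(k)}\,.
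\end{equation}
With \eqref{Ewindow} and \eqref{EM}, this gives $a_k>0$ and the lower bound in
\eqref{Emain} along $k_n$. If \eqref{Ekappa} is a limit, we may take
$q_n=(2n/\alpha\kappa)^{1/\alpha}$ and $k_n=2n$.

An analytic continuation of $p$ would have Taylor coefficients $a_k/k!$, by
\eqref{Eexp}. This is excluded by \eqref{Emain}, since $1/\alpha>1$. The proof of
Theorem \ref{T1} is complete.

\paragraph{Proof of Theorem \ref{T2}.}
We group the sites into blocks, so that the hamiltonian has the form \eqref{EH} and
the ground states are constant. From now on, norms and constants refer to the
block lattice. A site is \emph{correct} if the configuration agrees with one ground
state on all sites at distance at most $1$ from it. A \emph{contour} $\Gamma$ is a
component of the set of incorrect sites, together with its spins. Normalize
$\mathcal H_0$ so that the ground states have energy zero. The Peierls condition
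says that, for some $\rho_0>0$, the $\mathcal H_0$-energy of the sites of any contour
is at least $\rho_0|\Gamma|$.

For a shape $I$, let $\Theta_j(I)$ be the sum of
$\exp\big(-\sum_{x\in I}U(\sigma_{x+\{0,1\}^d})\big)$ over the configurations equal to
$\psi_j$ outside $I^\circ$. We need the following result of Pirogov-Sinai theory,
due to Zahradn\'{\i}k \cite{Zah} (see also \cite{BI}), and only for real parameters.
There is a constant $C_0$ such that, for $\beta$ large and $\|V\|\leq\epsilon_0$
small, with $b_0=C_0(1+\beta\epsilon_0)$,
\begin{align}
\Theta_j(I)&\leq e^{p|I|+b_0|\partial I|}
&&\text{for all $j$ and all shapes $I$}\,,\label{EPS1}\\
\Theta_j(I)&\geq e^{p|I|-b_0|\partial I|}
&&\text{for at least one $j$ and all shapes $I$}\,.\label{EPS2}
\end{align}

Fix $\lambda$. Take as vacuum a ground state satisfying \eqref{EPS2}, and subtract its
energy from $U$. Then $p\geq0$, and $Z(D^\circ)\geq e^{p|D|-b_0|\partial D|}$.

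Consider a droplet of shape $D$ in the vacuum. The sites of the connected set
$\overline{\partial D}\cap(\partial D\cup D^c)$ are all incorrect, and those outside
$\bar D$ are correct. So there is a contour $\Gamma\subset\bar D$ that contains
$\partial D$ and $\bar D\setminus D$. Its energy is at least
$\beta(\rho_0-2\epsilon_0)|\Gamma|$. Each component $I$ of $D\setminus\Gamma$ is a
shape. The sites of $\partial I$ are correct for one ground state $\psi_{j(I)}$,
which is determined by $\Gamma$. Also $\sum_I|I|\leq|D|$ and
$\sum_I|\partial I|\leq3^d|\Gamma|$. Summing over the spins inside each $I$ and using
\eqref{EPS1}, we get
\begin{equation}
w(D)\leq\sum_{\Gamma\supset\partial D}
\exp\Big(-\big[\beta(\rho_0-2\epsilon_0)-(3^d+1)b_0\big]|\Gamma|\Big)\,.
\end{equation}
At most $C^n$ contours of $n$ sites contain a given site. Choosing $\epsilon_0$ small
and then $\beta_0$ large, we obtain \eqref{Estable}.

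Hence at each $\lambda$ near $\lambda^*$, some ground state is a stable vacuum. There
are finitely many ground states, so one of them is stable along a sequence
decreasing to $\lambda^*$, and one is stable along a sequence increasing to
$\lambda^*$. Theorem \ref{T1} applies to $\lambda-\lambda^*$ and to
$\lambda^*-\lambda$.

\paragraph{Proof of Theorem \ref{T3}.}
The existence of the transition follows from the usual chessboard argument
\cite{KS,CKS,Biskup}, which we recall because we need its estimates. Constants now
depend only on $d$ and $\|\Phi\|_\infty$.

Let $\Prob_L$ be the Gibbs measure of \eqref{Efluid} on a torus of even side $L$. It
is reflection positive with respect to planes of sites. Call a cube $x+\{0,1\}^d$
\emph{mixed} if $n$ is not constant on it. By the chessboard estimate
\cite{FILS,Biskup}, any $m$ given cubes are all mixed with probability at most
$\Prob_L(\text{all cubes are mixed})^{m/L^d}$. If all cubes are mixed, at least
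$2^{1-d}L^d$ bonds have $n_x\neq n_y$. Comparing with the empty and the full
configurations, we find that $m$ given cubes are mixed with probability at most
$\varepsilon^m$, where
\begin{equation}
\varepsilon=2\exp\big(2d\|\Phi\|_\infty-2^{1-d}J\big)\,,
\end{equation}
uniformly in $\mu$.

If $n_x\neq n_y$, then some connected set of mixed cubes contains or surrounds $x$ or
$y$, or has diameter at least $L/2$. The Peierls argument gives
$\Prob_L(n_x\neq n_y)\leq C\varepsilon$ for all $x,y$, when $J$ is large. At a point
where $p$ is differentiable, the empirical density converges in probability to
$p'(\mu)$. Averaging over $x$ and $y$, we get $2p'(1-p')\leq C\varepsilon$. Since $p'$
increases from $0$ to $1$, it jumps at some $\mu_c$ from a value at most
$C\varepsilon$ to a value at least $1-C\varepsilon$. Moreover $\mu_c\leq C$, because
$p(\mu)\geq\mu-d\|\Phi\|_\infty$, $p(0)\leq\log2+d\|\Phi\|_\infty$, and $p'\leq\frac12$
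below $\mu_c$.

Let $\mu<\mu_c$ be a point of differentiability. Fix a shape $D$, put
$A=\overline{\partial D}$, and take $L$ large. By the Markov property,
\begin{equation}\label{Eratio}
w(D)=\frac{\Prob_L(\bar D\setminus D\text{ is empty and }\partial D\text{ is full})}
{\Prob_L(A\text{ is empty})}\,.
\end{equation}
In the numerator, at least $2^{-d}|\partial D|$ given cubes are mixed. So the
numerator is at most $\varepsilon^{2^{-d}|\partial D|}$.

For the denominator, note that $\Prob_L(n_x=1)\leq2C\varepsilon$. With probability at
least $\frac12$, the set $A$ contains at most $4C\varepsilon|A|$ particles. There are at
most $2^{|A|}$ choices for their positions, and removing a particle raises the energy
by at most $C'J$. As $J\varepsilon\to0$ when $J\to\infty$,
\begin{equation}
\Prob_L(A\text{ is empty})\geq2^{-|A|-1}e^{-4CC'J\varepsilon|A|}\geq8^{-|A|}
\end{equation}
for large $J$. Since $|A|\leq3^d|\partial D|$, \eqref{Eratio} gives \eqref{Estable} for
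$J\geq J_0$. By continuity, \eqref{Estable} holds for all $\mu\leq\mu_c$, and Theorem
\ref{T1} applies.

\section{Discussion}
The competing phases enter the proof in two ways only. They make the droplets with
charge of volume order available at a surface cost, which is Lemma \ref{L1}. And they
fix the number $\kappa$. Their structure plays no other role, because the relevant
values of $\lambda$ are of order $1/R$ for a droplet of radius $R$. On that scale the
second order response of the displaced vacuum is of order $R^{d-2}$, which is
negligible compared with the surface $R^{d-1}$. At a triple point, in particular,
there is no need to know whether the dominant droplet contains one phase, or two
phases side by side, or one inside the other.

Formula \eqref{Emain} shows that $\kappa$ is determined by the pressure. It therefore
does not depend on the size of the blocks used to define droplets. It also links the
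divergence of the series with nucleation. The least value over $k$ of
$k!^{\frac1{d-1}}(\alpha\kappa)^{-k/\alpha}|\lambda|^k$ is
$e^{-(1+o(1))B(\lambda)}$ as $\lambda\to0$, where
\begin{equation}
B(\lambda)=\frac{(\alpha\kappa)^d}{(d-1)|\lambda|^{d-1}}
=\max_{q>0}\big(\kappa q^\alpha-|\lambda|q\big)\,.
\end{equation}
This is the free energy barrier of the critical droplet in the classical theory, as
anticipated by Langer \cite{Langer}.

We end with the limits of these results. The lower bound is proved along a sequence of
orders, as in \cite{FP2}, whereas Isakov's less precise estimate for the Ising model
holds at all large orders. To obtain all even orders, it would suffice to show that
\eqref{Ekappa} is a limit. One expects this whenever a Wulff construction is
available, with $\kappa$ given by a variational problem for a cluster of bubbles, but
we have not proved it. Condition \eqref{Estable} requires the vacuum to be nearly
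frozen, so it does not cover the neighbourhood of a critical point, nor Kac potentials
uniformly in their range. Finally, we have not addressed the question, raised in
\cite{FP1}, of a continuation around the singularity through complex values of
$\lambda$.

\end{document}
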